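\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Essential accessibility does not imply ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pugh and Shub conjectured that an essentially accessible, volume
preserving, partially hyperbolic $C^2$ diffeomorphism is ergodic.
Burns and Wilkinson proved this for center bunched maps. We show that
the conjecture is false. For every finite $r$ we construct a volume
preserving, partially hyperbolic $C^r$ diffeomorphism that has an open
accessibility class of full volume and is not ergodic.

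The example answers two questions of P.~Zhang. An essentially
accessible map can have mutually singular $acip$'s, and a
bi-essentially saturated set need not be essentially bi-saturated.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold with a smooth probability volume
$m$. A diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if it
has an invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s$ and
$E^u$ nontrivial, such that in some Riemannian metric
\[
\|Df v^s\|\le\nu<\gamma\le\|Df v^c\|\le\tilde\gamma^{-1}
<\tilde\nu^{-1}\le\|Df v^u\|
\]
for all unit vectors $v^*\in E^*$. Here $\nu,\tilde\nu<1$ and
$\gamma,\tilde\gamma$ are continuous positive functions. The map is
\emph{center bunched} if they can be chosen with
$\nu,\tilde\nu<\gamma\tilde\gamma$.

The bundles $E^s$ and $E^u$ are tangent to foliations $\mathcal W^s$
and $\mathcal W^u$. The \emph{accessibility class} of a point consists
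of the points that can be reached from it along finitely many arcs in
leaves of these foliations. A union of classes is \emph{bi-saturated}.
One calls $f$ \emph{accessible} if there is only one class, and
\emph{essentially accessible} if every measurable bi-saturated set has
volume $0$ or $1$. Pugh and Shub \cite{PS1,PS2} proposed the following
as the measure-theoretic half of their program on stable ergodicity.

\medskip
\noindent\textbf{Conjecture.} \emph{A volume preserving, partially
hyperbolic $C^2$ diffeomorphism that is essentially accessible is
ergodic.}
\medskip

After \cite{BP,GPS,PS1,PS2}, Burns and Wilkinson \cite{BW} proved the
conjecture for center bunched maps; see also \cite{RHRHU} for
one-dimensional center. Bunching has since been weakened to a
nonuniform condition \cite{ABW} and, for certain two-dimensional
centers, to a one-sided condition \cite{Co}. As reported in \cite{RH},
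Feng and Zhu have announced the $C^r$ density of stable accessibility,
and Burns, F.~Rodriguez Hertz, J.~Rodriguez Hertz, Ures and Wilkinson
have announced that ergodicity holds on a $C^r$ open and dense set of
stably accessible maps, $r>2$. These results concern typical maps and
leave the conjecture undecided. We disprove it in every finite
smoothness class.

\medskip
\noindent\textbf{Theorem A.} \emph{For every integer $r\ge2$ there are
a closed connected manifold $M$, a smooth volume $m$, and a $C^r$
diffeomorphism $f$ of $M$ preserving $m$, such that}
\begin{enumerate}
\item \emph{$f$ is partially hyperbolic, with constant
$\nu,\tilde\nu,\gamma,\tilde\gamma$;}
\item \emph{$f$ has an open accessibility class of full volume, and so
is essentially accessible;}
\item \emph{$f$ is not ergodic.}
\end{enumerate}
\emph{The manifold is a product $\T^n\times V$, the map $f$ is a skew
product over a linear Anosov map of $\T^n$, and the center leaves are
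the fibers $\{x\}\times V$.}
\medskip

Burns and Wilkinson asked in the introduction of \cite{BW} whether
bunching can be dropped at least when the center is smooth. For
essential accessibility, Theorem A shows that it cannot.

An invariant probability $\mu\ll m$ is called an $acip$. Zhang \cite{Z}
proved that if $f$ is essentially accessible, then each $acip$ has full
support and almost every orbit for it is dense. Under center bunching
he showed that the $acip$ is ergodic and equivalent to $m$, and he
asked whether ergodicity holds in general. He also asked whether every
\emph{bi-essentially saturated} set is \emph{essentially bi-saturated}.
The first term means that the set agrees mod $0$ with a union of stable
leaves and also with a union of unstable leaves. The second means that
it agrees mod $0$ with a bi-saturated set. Under bunching this
implication is the main step of \cite{BW}. Both questions have negative
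answers.

\medskip
\noindent\textbf{Corollary B.} \emph{The map $f$ of Theorem A has two
mutually singular $acip$'s, both of full support, and $m$-a.e.\ orbit
is dense. It has an invariant set that is bi-essentially saturated but
not essentially bi-saturated.}
\medskip

The holonomies around $su$-loops act on a center leaf, and they
preserve the trace of an invariant set mod $0$. With bunching they are
Lipschitz, so they preserve its density points. Without bunching they
are only H\"older continuous, and the following can happen.

\medskip
\noindent\textbf{Theorem C.} \emph{There are a set $A\subset\T^8$ with
$0<m(A)<1$ and a continuous family $(H_t)_{t\in\T}$ of volume
preserving homeomorphisms of $\T^8$ such that every $H_t$ preserves $A$
mod $0$, while the group generated by the $H_t$ acts transitively. Each
$H_t$ is a composition of $88$ H\"older continuous shears.}
\medskip

We prove a more precise form of Theorem C in Sections \ref{boxes} and
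\ref{family}. In Sections \ref{center}--\ref{access} we realize the
$H_t$ as holonomies. A H\"older shear is a sum of smooth shears on finer
and finer scales. We apply the $n$-th of them only after $n$ iterates
of the center dynamics have magnified its scale, and at that time it is
small in $C^r$. The center dynamics later undoes the magnification, and
so it keeps an invariant set modeled on $A$.

Several ingredients have classical sources. Approximation by
permutations of cubes is in the spirit of Oxtoby and Ulam \cite{OU}.
Undoing a flow by running it backwards is the mirror principle of
Wilson's plugs \cite{Wi}. Creating accessibility along loops that meet
the perturbation only once follows Dolgopyat and Wilkinson \cite{DW}.

\section{Shears preserving a finite union of boxes}\label{boxes}

This section is combinatorial. We show how to pass in small steps
between two compositions of shears that preserve a set, at the cost of
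a small change in the set. Here and in Section \ref{family}, $C$
denotes absolute constants.

Let $Y=\T^8$, where $\T=\R/\Z$, with the sup metric. A \emph{shear} in
direction $k$ is a map $y\mapsto y+g(y)e_k$ whose \emph{profile}
$g:Y\to\R$ is a bounded Borel function independent of $y_k$. It is a
volume preserving bijection. Shears in the same direction commute.

For $\gamma=1,\dots,4$, call $(k,l)=(2\gamma-1,2\gamma)$ the
\emph{pair} of $\gamma$, and form the word of length $22$
\begin{equation}\label{word}
\Gamma_\gamma=(k,l,k)\,(k,l,k,l)\,(1,2,\dots,8)\,(k,l,k,l)\,(k,l,k).
\end{equation}
Write $\Gamma_1\Gamma_2\Gamma_3\Gamma_4=(k(1),\dots,k(88))$. We also
use $\Gamma_\gamma$ for the corresponding set of positions. A
\emph{tuple} $g=(g_1,\dots,g_{88})$ consists of profiles of shears
$L_i$ in the directions $k(i)$. Put $H[g]=L_{88}\circ\dots\circ L_1$
and $\|g\|=\max_i\sup|g_i|$. We say that $g$ \emph{preserves} $A$ if
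$H[g](A)=A$.

\begin{definition}
A set of positions \emph{avoids} $\gamma$ if it is disjoint from
$\Gamma_\gamma$ and none of its directions is in the pair of $\gamma$.
Two tuples are \emph{adjacent} if the set of positions where they
differ avoids some $\gamma$.
\end{definition}

We will use the following observation.
\begin{itemize}
\item[$(*)$] Suppose two tuples differ only at one position $i$ and at
positions of $\Gamma_\gamma$ with direction in the pair of $\gamma$.
Then they are adjacent.
\end{itemize}
Indeed, only three of the four indices are excluded: $\gamma$, the
index of the word containing $i$, and the index of the pair containing
$k(i)$.

A \emph{grid} $\mathcal G=(N,\mathcal I)$ is an integer $N\ge2$ together
with a finite partition $\mathcal I$ of $\T$ into arcs $[a,a')$,
invariant under translation by $1/N$. Its \emph{size} is
$\#\mathcal I\ge N$, and its \emph{cells} are the products of eight
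arcs of $\mathcal I$. A tuple is \emph{on} $\mathcal G$ if its profiles
are constant on cells and take values in $\frac1N\Z$. Its shears then
permute the cells by translations. We \emph{refine} a grid by replacing
$N$ with a multiple $N'$, adding finitely many endpoints, and taking all
translates of the endpoints by $\frac1{N'}\Z$. The new size is at most
$N'$ times the number of old and added endpoints.

\begin{lemma}\label{chain}
Let $\mathcal G=(N,\mathcal I)$ be a grid of size at most
$R\in\mathbb N$, let $A$ be a union of cells, and fix $\gamma$. There
are a refinement $\mathcal G'$ of size at most $R^C$ and a union $A'$
of its cells, with $m(A\triangle A')\le8/R$, such that the following
hold.
\begin{enumerate}
\item[(a)] Every tuple on $\mathcal G$ that preserves $A$ preserves
$A'$.
\item[(b)] Let $g,g'$ be tuples on $\mathcal G$ that preserve $A$,
satisfy $\|g-g'\|\le1$, and differ only on a set $J$ of positions
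avoiding $\gamma$. Then they are joined by a chain of at most $R^C$
tuples on $\mathcal G'$, all preserving $A'$ and all within
$\|g-g'\|+1/N$ of $g$. Consecutive tuples of the chain are adjacent and
within $2/N$ of each other.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(k,l)$ be the pair of $\gamma$ and $\mathcal Q$ the set of cells.
Two cells have the same \emph{type} if they differ by a translation in
$(\frac1N\Z)^8$.

\emph{Step 1: the set $A'$.} Put $n_*=16\#\mathcal Q+1$. Divide
$\{0,\dots,n_*-1\}$ into the index $0$, a set of $8\#\mathcal Q$
\emph{storage} indices, and, for each of the eight directions, a set of
$\#\mathcal Q$ \emph{carrier} indices. Let
$\mathcal F=\{0,\dots,n_*\#\mathcal I-1\}$, and fix a bijection
$(n,\iota)\mapsto\langle n,\iota\rangle$ from
$\{0,\dots,n_*-1\}\times\mathcal I$ onto $\mathcal F$.

Put $N_1=NR^2$ and $p=R\#\mathcal F$. Cut $\T$ into the \emph{blocks}
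$[j/N_1,(j+1)/N_1)$, and cut each block into $p$ equal \emph{pieces},
numbered $0,\dots,p-1$. The \emph{register} of $y$ is the pair
$(\psi_k,\psi_l)$ of the numbers of the pieces containing $y_k$ and
$y_l$. The \emph{cross} is the set of registers with
$\psi_k\in\mathcal F$ or $\psi_l\in\mathcal F$. Call $y$ \emph{inner}
if, for each of $y_k$ and $y_l$, its block and the two neighboring
blocks lie in one arc of $\mathcal I$.

Let $[q,\alpha]$ be the set of inner points of the cell $q$ with
register $\alpha$. A translation in $(\frac1N\Z)^8$ that carries $q$ to
$q'$ carries $[q,\alpha]$ onto $[q',\alpha]$. Define $A'$ as the union
of
\begin{itemize}
\item the sets $[q,\alpha]$ with $q\subset A$ and $\alpha$ outside the
cross, and
\item the sets $[q,(n,n)]$ with $q\in\mathcal Q$ arbitrary and $n$ a
storage index.
\end{itemize}
Then (a) is clear. The points that are not inner have volume at most
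$6/R$, and the cross has volume at most $2/R$. So
$m(A\triangle A')\le8/R$. Let $\mathcal G'$ be the refinement with
$N'=pN_1$ and added endpoint $0$.

\emph{Step 2: changing one register at a time.} Choose tuples
$g=u^0,u^1,\dots,u^s=g'$ on $\mathcal G$, with $s\le88N$, lying
pointwise between $g$ and $g'$, such that each step changes one position
of $J$ by at most $1/N$. Order the registers linearly. Let
$v^{\alpha,n}$ equal $g'$ on the registers before $\alpha$, $u^n$ on
$\alpha$, and $g$ on the registers after $\alpha$. This is a tuple,
because no position of $J$ has direction $k$ or $l$. It agrees with $g$
on $\Gamma_\gamma$, and its shears do not change registers.

Define a tuple $c$ supported on the middle part $(1,\dots,8)$ of
$\Gamma_\gamma$. Its profile in direction $i$ is $1/N$ where $\psi_l$
is a carrier index for direction $i$, and $0$ elsewhere. For $i=l$ use
$\psi_k$ in place of $\psi_l$.

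We follow the images of $A'$ under the successive shears of a tuple,
and call their points \emph{occupied}. Under $v^{\alpha,n}$, no occupied
point ever has a carrier index as an entry of its register. So adding
some or all entries of $c$ has no effect on these images. If
$n\in\{0,s\}$, or if $\alpha$ is in the cross, then $v^{\alpha,n}$
preserves $A'$, and hence so does $v^{\alpha,n}+c$. In these cases put
$\delta^{\alpha,n}=0$.

\smallskip
\noindent\textbf{Claim.} In the remaining cases there is a tuple
$\delta^{\alpha,n}$ on $\mathcal G'$, of norm at most $1/N_1$ and
supported on the other $14$ positions of $\Gamma_\gamma$, such that
$v^{\alpha,n}+c+\delta^{\alpha,n}$ preserves $A'$.
\smallskip

The claim gives (b). Starting from $g$, add the entries of $c$ one at a
time. Then run through the tuples $v^{\alpha,n}+c+\delta^{\alpha,n}$ in
lexicographic order, and finally remove the entries of $c$ one at a
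time. Adjacency follows from $(*)$, and the bounds are immediate.

\emph{Step 3: proof of the claim.} Inside $\Gamma_\gamma$ we use moving
labels. The cell \emph{labeled} $q$ at a position is the image of $q$
under the shears of $g$ at the earlier positions of $\Gamma_\gamma$. At
each position we think of the added shear as acting first and of the
shear of $g$ as acting second. The latter changes neither labels nor
registers.

On entering $\Gamma_\gamma$, the register $\alpha$ is occupied in the
cells with labels in some set $E\subset\mathcal Q$. For $A'$ to be
preserved, it must be occupied on leaving $\Gamma_\gamma$ in the cells
with labels in a certain set $E'$. Both sets are images of the set of
cells of $A$ under type preserving permutations. So they have the same
number of cells of each type. It suffices to change $E$ into $E'$ and
restore all other registers. We do this with the five parts of
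\eqref{word}. Displacements in the directions $k$ and $l$ are counted
in pieces.

\emph{Extraction and insertion.} Write $\alpha=(\alpha_k,\alpha_l)$. In
the first part, move the points with $\psi_l=\alpha_l$ by $-\alpha_k$
in direction $k$. Then move the points with $\psi_k=0$ by $-\alpha_l$
in direction $l$, and then those with $\psi_l=\alpha_l$ by $+\alpha_k$
in direction $k$. Occupied points move at most into a neighboring
block, so they keep their labels. The only occupied points moved by the
second shear come from $\alpha$. The net effect is to transfer the
content of $\alpha$ to the empty register $(0,0)$. In the last part, the
same shears with $+\alpha_l$ in place of $-\alpha_l$ transfer the
content of $(0,0)$ to the empty register $\alpha$.

\emph{Sorting.} Suppose that the occupied registers of the cross are
among the $(j,j)$ with $j<n_*$. Let $(\pi_q)_{q\in\mathcal Q}$ be
arbitrary permutations of $\{0,\dots,n_*-1\}$. We show that a part
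$(k,l,k,l)$ can move $[q,(j,j)]$ to $[q,(j',j')]$, where
$j'=\pi_q(j)$, for all labels $q$ and all $j$, without moving any
register outside the cross.

Let $\iota$ be the $l$-th side of the cell labeled $q$ at the first of
the four positions; it is the same at the second. Let $\iota'$ be the
$k$-th side of that cell at the fourth position. Within each block, use
the moves
\[
(j,j)\to(\langle j,\iota\rangle,j)
\to(\langle j,\iota\rangle,\langle j',\iota'\rangle)
\to(j',\langle j',\iota'\rangle)\to(j',j').
\]
A profile in direction $k$ may depend on $\psi_l$ and on all sides of
the current cell except the $k$-th, and symmetrically for $l$. We check
that these data determine each displacement.
\begin{itemize}
\item The first shear sees $j$ and $\iota$.
\item The second sees $\langle j,\iota\rangle$ and all sides but the
$l$-th, which is $\iota$. So it knows $q$ and $j$.
\item The third sees $\langle j',\iota'\rangle$ and all sides but the
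$k$-th. These sides are the same at the fourth position, where the
$k$-th side is $\iota'$. So it knows $q$ and $j'$.
\item The fourth sees $j'$ and $\iota'$.
\end{itemize}
Set the profiles to zero on data that do not occur. They then vanish on
every register outside the cross.

\emph{Transport.} Suppose again that the occupied registers of the
cross are of the form $(j,j)$. If $j$ is a carrier index for direction
$i$, the middle part moves $[q,(j,j)]$ to $[s_i(q),(j,j)]$, and it
moves no other occupied points. Up to the common relabeling at the
start of this part,
\[
s_i=(L_{i-1}\cdots L_1)^{-1}\,\tau_i\,(L_{i-1}\cdots L_1).
\]
Here $L_1,\dots,L_8$ are the shears of $g$ in this part, and $\tau_i$ is
the translation by $e_i/N$. The maps $L_1,\dots,L_{i-1}$ preserve each
orbit of $(\frac1N\Z)^{i-1}\times\{0\}$ in $\mathcal Q$. By induction on
$i$, the orbits of the group generated by $s_1,\dots,s_i$ are those of
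$(\frac1N\Z)^i\times\{0\}$. So $s_1,\dots,s_8$ act transitively on each
type.

Match $E$ with $E'$ type by type. Join each matched pair by a simple
path made of steps $q\to s_i(q)$. Let $\phi_i(q)\le\#\mathcal Q$ be the
number of paths that use the step $q\to s_i(q)$. Then
\begin{equation}\label{flux}
1_E(q)+\sum_i\phi_i(s_i^{-1}q)-\sum_i\phi_i(q)=1_{E'}(q).
\end{equation}
After the extraction, use the first sorting to move, in each cell $q$
and for each $i$, the contents of $\phi_i(q)$ storage registers to
carrier registers for direction $i$. By \eqref{flux}, after the
transport the cell $q$ has exactly $8\#\mathcal Q+1_{E'}(q)$ occupied
registers in the cross. Use the second sorting to fill the storage
registers, and to fill $(0,0)$ exactly when $q\in E'$. The insertion
completes the proof.
\end{proof}

The next lemma breaks the jumps of a tuple into small jumps at
prescribed places.

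\begin{lemma}\label{average}
Let $\mathcal G=(N,\mathcal I)$ be a grid, $A$ a union of cells and
$\eta>0$. Let $\mathcal N$ be a finite $\delta$-separated subset of
$\T$. Suppose it is the disjoint union of
$\mathcal N^1,\dots,\mathcal N^R$, and that consecutive points of each
$\mathcal N^\omega$ are less than $3\eta$ apart. Let $\pi_\omega$ move
each coordinate to the nearest point of $\mathcal N^\omega$ at or to the
left of it, and put
\[
Sg=\frac1R\sum_{\omega=1}^R g\circ\pi_\omega .
\]
There are a refinement $\mathcal G'$ of size at most
$RN(2\#\mathcal I+\#\mathcal N)$ and a union $A'$ of its cells, with
$m(A\triangle A')\le24\eta\#\mathcal I$, such that for every tuple $g$
on $\mathcal G$ preserving $A$:
\begin{enumerate}
\item[(a)] $Sg$ is a tuple on $\mathcal G'$ and preserves $A'$;
\item[(b)] $(Sg)_i$ is locally constant at $y$ unless
$y_k\in\mathcal N$ for some $k\ne k(i)$;
\item[(c)] $Sg$ oscillates by at most $16\|g\|/R$ on sets of diameter
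less than $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O$ be the union of the arcs $[a,a+3\eta)$ over the endpoints $a$
of $\mathcal I$. Put $Y'=(\T\setminus O)^8$ and $A'=A\cap Y'$. Refine
$\mathcal G$ with $N'=RN$, adding $\mathcal N$ and the points
$a+3\eta$. On $Y'$ we have $Sg=g$. Every shear of $g$ preserves $Y'$,
since $O$ is invariant under translation by $1/N$. Hence $H[Sg]=H[g]$ on
$Y'$, which gives (a). Item (b) is clear. On a set of diameter less than
$\delta$, at most eight of the maps $\pi_\omega$ are nonconstant. This
gives (c).
\end{proof}

\section{A transitive family with an invariant set}\label{family}

In this section we iterate the two lemmas and prove Theorem C. We also
control where the limiting profiles fail to be locally constant.

Fix $\sigma=10^{-3}$, and write $\|\cdot\|$ also for the distance to
$\Z$. For real $b\ge10^4$ and $n\ge1$ let
\[
K_n=\{y\in\T:\ \|\sigma b^n\tilde y\|\ge10\sigma
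\text{ for every lift }\tilde y\in[-2,2]\text{ of }y\}.
\]

\begin{lemma}\label{cantor}
Let $n\ge0$ and $R\ge1$ be integers. Every arc of length $b^{-n}$
contains $R$ points of $\bigcap_{j>n}K_j$ at distance at least
$b^{-n-1}R^{-2}$ from each other and from the ends of the arc.
\end{lemma}

\begin{proof}
Take $\lfloor b\rfloor$ consecutive closed subarcs of length
$b^{-n-1}$. At most six lifts of the arc meet $[-2,2]$. On each of them,
$\sigma b^{n+1}\tilde y$ meets at most $\sigma b+2$ components of
$\{\|\cdot\|<10\sigma\}$, and each component affects at most $22$
subarcs. So all but $132(\sigma b+2)$ subarcs lie in $K_{n+1}$. Among
them are at least $\sqrt b$ that are $b^{-n-1}$ apart from each other
and from the ends.

Repeat this indefinitely inside the chosen subarcs. Let $i\ge1$ be
minimal with $b^{i/2}\ge R$, so that $b^i\le bR^2$. Choose limit points
in $R$ different arcs of generation $i$.
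\end{proof}

\begin{proposition}\label{path}
There is an absolute constant $\theta\in(0,1)$ with the following
property. For every $b\ge10^4$ there are a Borel set $A\subset Y$ with
$0<m(A)<1$ and tuples $g(t,\cdot)$, $t\in\T$, that are
$\theta$-H\"older in $(t,y)$, such that the homeomorphisms
$H_t=H[g(t,\cdot)]$ satisfy:
\begin{enumerate}
\item $H_t(A)=A$ mod $0$ for every $t$;
\item the maps $H_0^{-1}H_t$ generate a group acting transitively on
$Y$;
\item $g_i$ is locally constant outside the set $\Sigma_i$ of those
$(t,y)$ such that, for every $n\ge1$, one of the eight coordinates $t$,
$y_k$ $(k\ne k(i))$ is within $4b^{-n}$ of $K_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $N_0\ge b$ be a large integer. Put $R_{-1}=N_0$ and
$R_j=R_{j-1}^d$, where $d$ is a large absolute integer. We construct
grids $\mathcal G_j$, unions of cells $A_j$, finite sets
$\mathcal T_j,\mathcal N_j\subset\T$, increasing integers $n_j$, and
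tuples $g^j(t,\cdot)$ on $\mathcal G_j$ that preserve $A_j$ and have
norm at most $2$. The tuple $g^j(t,\cdot)$ is constant for $t$ in each
half-open arc between consecutive points of $\mathcal T_j$. We require:
\begin{enumerate}
\item[(i)] The size of $\mathcal G_j$ and the number $b^{n_j}$ are at
most $R_j$, and $\mathcal T_j$ is $1/R_j$-separated.
\item[(ii)] The tuples on consecutive arcs are adjacent and within
$32/R_{j-1}$ of each other. Each of them oscillates by at most
$32/R_{j-1}$ on sets of diameter less than $1/R_j$.
\item[(iii)] $\mathcal T_j\cup\mathcal N_j\subset\bigcap_{n>n_j}K_n$,
and $g_i^j$ is locally constant at $(t,y)$ unless $t\in\mathcal T_j$ or
$y_k\in\mathcal N_j$ for some $k\ne k(i)$.
\end{enumerate}

\emph{The start.} Let $\mathcal G_0$ have $N=N_0$ and endpoints
$\frac1{2N_0}\Z$, and let
$A_0=\{y:\lfloor2N_0y_1\rfloor\text{ is even}\}$. For $k=1,\dots,8$ in
turn, let one profile in direction $k$ run through constants from $0$
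to $-1$, then to $1$, then back to $0$, in steps of $1/N_0$, while the
other profiles vanish. Place the $32N_0$ jumps in $(0,1)$ by Lemma
\ref{cantor}. This defines $g^0$, with $g^0(0,\cdot)=0$. Put $n_0=0$
and $\mathcal N_0=\emptyset$.

\emph{The inductive step.} Write $R=R_j$, and refine $\mathcal G_j$ by
multiplying $N$ by $R$. Assign to each point of $\mathcal T_j$ an index
$\gamma$ avoided by the positions that change there. Apply Lemma
\ref{chain} four times in succession, for $\gamma=1,\dots,4$, using
each time a size bound that is at least $R$. By part (a) of that lemma,
the tuples already constructed preserve each new set. We obtain a grid
$\mathcal G$ of size at most $R^C$ and a set within $32/R$ of $A_j$ in
measure. For each $t'\in\mathcal T_j$ we obtain a chain of length at
most $R^C$, with steps at most $2/R$, from the tuple on the left of
$t'$ to the tuple on its right.

Let $n_{j+1}$ be the least integer such that $\eta=b^{-n_{j+1}}$
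satisfies $\eta R\cdot\mathrm{size}(\mathcal G)\le1$. Then
$n_{j+1}>n_j$ and $3\eta<1/R$. Also $\eta\ge R^{-C}$, because
$b\le R$. Replace the jump at $t'$ by its chain, placing the new jumps
at points of $[t',t'+\eta]$ given by Lemma \ref{cantor}. These points
form $\mathcal T_{j+1}$.

Next take $\lfloor1/\eta\rfloor$ consecutive arcs of length $\eta$, and
choose $R$ points in each by Lemma \ref{cantor}. They form
$\mathcal N_{j+1}$, and the $\omega$-th points of the arcs form
$\mathcal N^\omega$. Apply Lemma \ref{average} to all the tuples. This
gives $\mathcal G_{j+1}$, $A_{j+1}$ and $g^{j+1}$.

The operator $S$ acts position by position and does not increase norms,
so it respects adjacency and the bounds on steps. All sizes and inverse
separations are at most $R^C$. Hence (i)--(iii) hold for $j+1$ if $d$
is large enough, independently of $b$. By (ii) and Lemma
\ref{chain}(b), inserting the chains changes $g^j$ by at most
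$65/R_{j-1}$. By (ii), $\|Sg^j-g^j\|\le32/R_{j-1}$. Therefore
\[
\|g^{j+1}-g^j\|\le100/R_{j-1},\qquad
m(A_{j+1}\triangle A_j)\le C/R_j .
\]
In particular the norms stay below $2$.

\emph{The limit.} We have $g^j\to g$ uniformly, with
$\|g-g^j\|\le200/R_{j-1}$. Also $A_j\to A$ in measure, and $m(A)$ is
close to $1/2$. Consider two points of $\T\times Y$ whose distance lies
in $[1/R_{j+1},1/R_j)$. By (i) and (ii), their values under $g$ differ
by at most $C/R_{j-1}=CR_{j+1}^{-1/d^2}$. So $g$ is H\"older with
exponent $\theta=d^{-2}$.

For each $t$, the volume preserving bijections $H[g^j(t,\cdot)]$
converge uniformly to $H_t$. Approximating $1_A$ in $L^1$ by continuous
functions, we get $1_{A_j}\circ H[g^j(t,\cdot)]\to1_A\circ H_t$ in
$L^1$. This proves (1).

For (2), let $[t_k^-,t_k^+]$ be an interval on which $g^0$ runs from
the translation by $-e_k$ to the translation by $e_k$. Fix $y$, and for
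$t_k\in[t_k^-,t_k^+]$ consider the lifted displacement of $y$ under
$H_0^{-1}H_{t_8}\circ\dots\circ H_0^{-1}H_{t_1}$. It is a continuous
function of $(t_1,\dots,t_8)$. For large $N_0$ it is within $1/2$ of
the displacement computed with $g^0$. So its $k$-th component is at
most $-1/2$ on the face $t_k=t_k^-$, and at least $1/2$ on the face
$t_k=t_k^+$. By the Poincar\'e--Miranda theorem, it takes every value
in $[-\frac12,\frac12]^8$.

For (3), suppose that for some $n$ all eight coordinates of $(t,y)$ are
farther than $4b^{-n}$ from $K_n$. Choose $j$ with $n_j<n\le n_{j+1}$.
By (iii), $g^j_i$ is constant on the ball of radius $4b^{-n}$ about
$(t,y)$, and the $t$-projection of this ball misses $\mathcal T_j$.
Both properties pass from stage $j$ to stage $j+1$, with the same
constant value, if the radius is reduced by $3b^{-n_{j+1}}$. The same
holds at all later stages. Since $\sum_{j'>j}3b^{-n_{j'}}<4b^{-n}$, the
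function $g_i$ is constant near $(t,y)$.
\end{proof}

Theorem C follows from this proposition.

\section{A center flow that magnifies and returns}\label{center}

Fix $r$ and an integer $\ell\ge5r/\theta$. In this section we build a
smooth flow whose orbits run along an Anosov flow and then retrace
their steps.

We need a matrix $P\in SL(\ell+1,\Z)$, diagonalizable over $\R$, with
one eigenvalue $b>1$ and with all other eigenvalues in
\begin{equation}\label{rho}
[e^{-1.1\rho},e^{-0.9\rho}],\qquad\rho=(\log b)/\ell .
\end{equation}
Such matrices exist with $b$ arbitrarily large. Indeed, take a totally
real field of degree $\ell+1$. By Dirichlet's theorem, the logarithmic
vectors of the squares of its units form a lattice in the hyperplane of
coordinate sum zero. Choose a lattice point near a large multiple of
$(1,-1/\ell,\dots,-1/\ell)$, and let $P$ be multiplication by the
corresponding unit on the ring of integers. After permuting
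coordinates, $P$ has an eigenvector $e$ for $b$ with first coordinate
$1$.

Let $D=([0,1]\times(\T^{\ell+1})^8)/\!\sim$, where $(1,x)\sim(0,Px)$
and $P$ acts on each factor of $x=(x^1,\dots,x^8)$. We write points of
$D$ as $q=(s,x)$. The suspension flow $\varphi^\tau$, generated by
$\partial_s$, preserves volume and is ergodic. Put
\[
\beta(s,x)=\beta_1(s)\prod_{j=1}^8\beta_2(x^j_1).
\]
Here $\beta_1:\R\to[0,2]$ is smooth, is positive exactly on
$(0.1,0.9)$, and has integral $1$. The function $\beta_2:\T\to[0,1]$ is
smooth, equals $1$ where $\|\cdot\|\le2\sigma$, and vanishes where
$\|\cdot\|\ge3\sigma$.

Let $\mathbb S$ be a long circle with coordinate $\zeta$, and let
$I=(-3,0)\subset\mathbb S$. Choose a smooth function
$a:\mathbb S\to[-1/\ell,1]$ with $\int a=0$ that is positive on
$(0,1]$, equals $1$ on $[\frac14,1]$, and vanishes exactly on
$\overline I$ and at one other point. The functions $a$ and $\beta_1$
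do not depend on $P$. Now fix $P$ so that $b\ge10^4$ and
$\rho\ge\sup|a'|+\sup|\beta_1'|$.

Let $T_0$ be the time-one map of the divergence free vector field
\[
X=a(\zeta)\,\partial_s+\beta(q)\,\partial_\zeta
\qquad\text{on }D\times\mathbb S .
\]
Put $S_0=\{s:\frac12\le\int_s^1\beta_1\le\frac34\}$ and $I_0=[-2,-1]$.

\begin{lemma}\label{flow}
The following hold.
\begin{enumerate}
\item[(a)] All points at which an orbit of $X$ meets $D\times I$ have
the same $D$-coordinate. Almost every orbit of $T_0$ meets $D\times I$.
\item[(b)] There is a constant $C$ with $\|DT_0^n\|\le Cb^{1.1n}$ and
$\|DT_0^{-n}\|\le Ce^{1.2\rho n}$ for all $n\ge0$.
\item[(c)] There are $n_1\ge2$ and a diffeomorphism $\Upsilon$ of
$\R\times\mathbb S$ with the following property. Let $n\ge n_1$,
$(s,\zeta)\in S_0\times I_0$, and $\|x^j_1\|<2\sigma$ for all $j$.
Suppose that for each $1\le i\le n$ there is a $j$ with
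$\|(P^ix^j)_1\|>3\sigma$. Then $(s',\zeta')=\Upsilon(s,\zeta)$ has
$\zeta'\in(\frac14,1)$, and
\[
T_0^i((s,x),\zeta)=(\varphi^{s'+i-n_1}(0,x),\zeta')
\qquad(n_1\le i\le n).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $(q_0,\zeta_0)\in D\times I$. If $\beta(q_0)=0$, this point is
fixed. Otherwise write its orbit as $(\varphi^{\tau}q_0,\zeta)$, with
$\zeta$ lifted to $\R$. Differentiating in time shows that
\[
\int_0^{\tau}\beta(\varphi^uq_0)\,du=\int_{\zeta_0}^{\zeta}a .
\]
The right side vanishes whenever $\zeta$ projects into $I$. The left
side vanishes only for $\tau=0$, since $\beta\ge0$ and $\beta(q_0)>0$.

Now suppose that a $T_0$-orbit misses $D\times I$. Since
$0\le\dot\zeta\le2$, the coordinate $\zeta$ moves monotonically within
$\mathbb S\setminus I$. If the point is recurrent, $\zeta$ is therefore
constant. Then either $a(\zeta)=0$, or the $\varphi$-orbit of $q$
misses $\{\beta>0\}$. Outside $D\times I$ both alternatives define null
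sets, the second by ergodicity of $\varphi$.

(b) Use the frame formed by $\partial_s$, $\partial_\zeta$, and the
fields $\lambda^{-s}v$, where $v$ runs through an eigenbasis of $P$ in
each factor and $\lambda$ is the eigenvalue of $v$. The variational
equation is block triangular in this frame. The coefficient of
$\lambda^{-s}v$ evolves on its own, at the rate
$a(\zeta)\log\lambda\in[-1.1\rho,\log b]$. The remaining $2\times2$
diagonal block has nonzero entries $a'$ and $\partial_s\beta$, so its
norm is at most $\rho$. The coupling terms are bounded and contribute a
factor linear in $n$.

(c) Lift $s$ to $\R$. Up to time $n$ it stays below $n+1$. By
hypothesis, $\beta=\beta_1(s)$ along the orbit for $0\le s\le1$, and
$\beta=0$ for $1\le s\le n+1$. So $(s,\zeta)$ follows the planar system
$\dot s=a(\zeta)$, $\dot\zeta=\beta_1(s)$, as long as $s\ge0$.

Consider the solution of this system with initial value
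$(s_0,\zeta_0)\in S_0\times I_0$. It satisfies
$\int_{s_0}^s\beta_1=\int_0^\zeta a$. While $\zeta\le\frac14$, the
right side is at most $\frac14$, so $\beta_1(s)$ is bounded away from
zero. Thus $\zeta$ passes $\frac14$ in bounded time. From then on
$\dot s=1$, and $\zeta$ comes to rest in $(\frac14,1)$, because
$\int_{s_0}^1\beta_1\le\frac34$. Choose $n_1$ so that all these
solutions have $s>1$ at time $n_1$. Let $\Upsilon$ be the time-$n_1$
map of the planar system.
\end{proof}

\section{The example: an invariant set}\label{example}

In this section we define $f$ and prove that it is not ergodic. Apply
Proposition \ref{path} with the number $b$ just fixed. From now on,
constants may depend on all these choices, but not on $n$ or
$\varepsilon$. Put
\[
Z=Y\times\T\times\T\ni(y,t,w),\qquad V=Z\times D\times\mathbb S,
\qquad M=(\T^{\ell+1})^2\times V .
\]
We give $M$ the normalized product volume. Let $B=P^2\times P^2$ act on
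$(\T^{\ell+1})^2$, and let $\Omega=Z\times D\times I\subset V$.

\subsection*{Spreading the shears along the $w$-circle}
The map $\Theta(y,t)=(H_ty,t)$ is a composition of shears of
$Y\times\T$. The profile of a shear in direction $k$ is a function of
the eight coordinates $z=(t,(y_{k'})_{k'\ne k})\in\T^8$. Split each
profile by a smooth partition of unity, and then append the inverse
shears in reverse order. We obtain shears $L_1,\dots,L_{2n_0}$ with
\[
L_{n_0}\cdots L_1=\Theta,\qquad L_{2n_0}\cdots L_1=\mathrm{id}.
\]
The shear $L_i$ has a direction $k_i$ and a profile
$\chi_i(z)G_i(z)$. Here $G_i$ is one of the functions $g_1,\dots,g_{88}$
of Proposition \ref{path}, and $\chi_i$ is smooth and supported in the
interior of a closed cube $U_i\subset(-1,1)^8$ that embeds in $\T^8$.

Choose disjoint closed arcs $W_1,\dots,W_{2n_0}$, in this order, in the
$w$-circle, with $0$ in the gap before $W_1$ and $1/2$ in the gap after
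$W_{n_0}$. Let $c_i$ be a smooth function near $W_i$ that equals $0$
near the left end of $W_i$ and $1$ near the right end. For $w\in W_i$
put
\[
\Theta_w=L_i^{c_i(w)}L_{i-1}\cdots L_1,
\]
where the exponent multiplies the profile. Extend $\Theta_w$
continuously, so that it is constant on each gap. Then
$\Theta_0=\mathrm{id}$ and $\Theta_{1/2}=\Theta$. Define
\[
\mathcal A=\{(y,t,w)\in Z:\ \Theta_w^{-1}(y,t)\in A\times\T\}.
\]
By Proposition \ref{path}(1), over the two gaps containing $0$ and
$1/2$ the slices of $\mathcal A$ equal $A\times\T$ mod $0$.

\subsection*{The fiber map}
We use a standard consequence of the disc theorem and Moser's method
\cite{Mo}. Suppose that two orientation preserving embeddings of a
closed ball into a closed connected oriented manifold, of dimension at
least two, induce the same volume form. Then they differ by a
diffeomorphism that is smoothly isotopic to the identity through volume
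preserving diffeomorphisms.

Let $D_0\subset D$ be a small closed coordinate box. The fact above
gives, for each $i$, such a diffeomorphism $\Psi_i$ of $\T^8\times D$
with the following property. For $(z,q)\in U_i\times D_0$, the
$D$-component $(s,x)$ of $\Psi_i(z,q)$ satisfies
\begin{equation}\label{swap}
s\in\operatorname{int}S_0,\qquad x^j=\sigma z_je+v^j
\quad(1\le j\le8),
\end{equation}
where $v^j$ is a stable vector of $P$ with $|(P^nv^j)_1|<\sigma$ for
all $n\ge0$. To get the required embedding, send $z$ to the unstable
coordinates $u=\sigma z$, and send $q$ affinely to the remaining
coordinates of $\T^8\times D$, with the determinant that preserves
orientation and volume. Then take $D_0$ small.

Let $\Psi_i$ act trivially on $y_{k_i}$. Using the isotopies in the
gaps, we get a smooth volume preserving diffeomorphism $\Psi$ of $V$
that fixes $w$ and $\zeta$, does not depend on $\zeta$, and acts as
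$\Psi_i$ over $W_i$. Put
\[
T=\Psi^{-1}\circ(\mathrm{id}_Z\times T_0)\circ\Psi,\qquad F=B\times T.
\]
Over $W_i$, the map $T$ commutes with translations of $y_{k_i}$.

Let $E_0\subset V$ be the union of the orbits of $\Psi^*X$ that meet
$\mathcal A\times D\times I$. It is $T$-invariant. By Lemma
\ref{flow}(a), $E_0\cap\Omega=\mathcal A\times D\times I$. In
particular, neither $E_0$ nor its complement is null.

\subsection*{A continuous model}
Let $\chi(q,\zeta)$ be smooth, supported in the interior of
$D_0\times I_0$, and equal to $1$ at some point $(q_0,\zeta_0)$. Let
$\chi'(w)$ be smooth, supported in the gaps containing $0$ and $1/2$,
and equal to $1$ at these two points. Let $h^0_\tau,\dots,h^J_\tau$ be
the flows on $V$ of the following divergence free vector fields:
\begin{itemize}
\item $X_0=\chi\,\partial_w$ and $X_1=\chi\chi'\,\partial_t$;
\item fields $X_2,\dots,X_J$ on $D\times\mathbb S$ that vanish outside
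$D\times I$ and span the tangent space at every point of $D\times I$.
\end{itemize}
For the latter, take the fields dual to the forms $d(\kappa\alpha_j)$.
Here $\kappa(\zeta)\ge0$ is smooth and positive exactly on $I$, and the
$\alpha_j$ are finitely many forms of codegree two whose $1$-jets span
at every point.

Put $\widehat h^j_\tau=h^j_\tau$ for $j\ge1$, and
\[
\widehat h^0_\tau(y,t,w,q,\zeta)
=\big(\Theta_{w+\tau\chi}\Theta_w^{-1}(y,t),\,w+\tau\chi,\,q,\,\zeta\big).
\]
All the $\widehat h^j$ are volume preserving continuous flows. They are
the identity outside $\Omega$ and preserve $\mathcal A\times D\times I$
mod $0$. Hence they preserve $E_0$ mod $0$.

Let $o\ne0$ be a homoclinic point of $P^2$ for the fixed point
$0\in\T^{\ell+1}$. Choose a neighborhood $U$ of $o$ that contains
neither $0$ nor any other point of the orbit of $o$, and such that
$P^{2j}U\cap U=\emptyset$ for $1\le j\le n_1$. Put
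$\xi_j(x_1,x_2)=\xi(x_1)\xi_j'(x_2)$ for $0\le j\le J$. Here $\xi$ is
smooth, supported in $U$, and $\xi(o)=1$. The functions $\xi_j'$ are
smooth, have disjoint supports, and have range $[-1,1]$. For small
$\varepsilon>0$ define maps of $M$ by
\[
h(x,p)=(x,h^j_{\varepsilon\xi_j(x)}p),\qquad
\widehat h(x,p)=(x,\widehat h^j_{\varepsilon\xi_j(x)}p)
\qquad(x\in\operatorname{supp}\xi_j),
\]
and as the identity elsewhere. The homeomorphism $F\circ\widehat h$
preserves volume, and it preserves $(\T^{\ell+1})^2\times E_0$ mod $0$.
We now conjugate it to a $C^r$ diffeomorphism.

\subsection*{Smoothing the model}
Let $\mathcal S$ be the space of continuous functions on $M$ that
vanish for $w\notin\bigcup W_i$ and are independent of $y_{k_i}$ over
$W_i$. For $\phi\in\mathcal S$, let $\mathsf G_\phi$ add $\phi$ to
$y_{k_i}$ over each $W_i$. It is a volume preserving homeomorphism, and
\begin{equation}\label{rules}
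\mathsf G_\phi\mathsf G_{\phi'}=\mathsf G_{\phi+\phi'},\qquad
F\mathsf G_\phi=\mathsf G_{\phi\circ F^{-1}}F .
\end{equation}
For small $\varepsilon$ we have $\widehat h=\mathsf G_\Phi\circ h$,
where $\Phi\in\mathcal S$ is given over $W_i$ by
\begin{equation}\label{Phi}
\Phi=\big[c_i(w)-c_i\big(w-\varepsilon\xi_0(x)\chi(q,\zeta)\big)\big]\,
\chi_i(z)\,G_i(z).
\end{equation}

Let $G_{i,n}$ be the convolution of $G_i$ with a standard mollifier of
radius $b^{-n}$, and put $\Delta_{i,n}=G_{i,n+1}-G_{i,n}$. Since $G_i$
is $\theta$-H\"older,
\begin{equation}\label{moll}
\|D^j\Delta_{i,n}\|\le Cb^{(j-\theta)n}\qquad(0\le j\le r).
\end{equation}
For $n\ge n_1$, define $\Phi_n$ by \eqref{Phi} with $\Delta_{i,n}$ in
place of $G_i$. Define $\Phi_1$ with $G_{i,n_1}$ in place of $G_i$, and
put $\Phi_n=0$ for $1<n<n_1$. These are smooth functions in
$\mathcal S$, with $\Phi=\sum_n\Phi_n$ and
$\sup|\Phi_n|\le C\varepsilon b^{-\theta n}$. They are supported in
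$\mathcal U=U\times\T^{\ell+1}\times\Omega$.

\begin{lemma}\label{tower}
For every $n\ge1$ we have
$\|\Phi_n\circ F^{-n}\|_{C^r}\le C\varepsilon b^{-\theta n/2}$, and
$\Phi_n\circ F^{-j}=0$ on $\mathcal U$ for $1\le j\le n$.
\end{lemma}

\begin{proof}
The case $n<n_1$ is clear. Let $n\ge n_1$ and work over $W_i$. By
Proposition \ref{path}(3), $\Delta_{i,n}$ is supported within $b^{-n}$
of the corresponding set $\Sigma$. Let $z\in U_i$ lie in this support,
and let $1\le n'\le n$. Then some coordinate $z_j$ is within $5b^{-n'}$
of $K_{n'}$, so $\|\sigma b^{n'}z_j\|\ge5\sigma$. By \eqref{swap},
$\|(P^{n'}x^j)_1\|>4\sigma$, while $\|x^{j'}_1\|<2\sigma$ for all $j'$.
Thus Lemma \ref{flow}(c) applies on a neighborhood of the image of
$\operatorname{supp}\Phi_n$ under $\Psi$.

In particular $\zeta\in(\frac14,1)$ on $F^j(\operatorname{supp}\Phi_n)$
for $n_1\le j\le n$, so this set misses $\mathcal U$. For
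$1\le j\le n_1$ it misses $\mathcal U$ by the choice of $U$.

For the estimate we conjugate by $\Psi$, which changes $C^r$ norms by a
bounded factor. Then $\Phi_n$ becomes
$\mathsf e\cdot\Delta_{i,n}(u/\sigma)$, where $u$ denotes the unstable
coordinates in \eqref{swap}. The smooth factor $\mathsf e$ is
independent of $n$ and has $C^r$ norm $O(\varepsilon)$.

Near $F^n(\operatorname{supp}\Phi_n)$, use the standard charts of $M$,
which are linear in the torus variables. By Lemma \ref{flow}(c), in
these charts $F^{-n}$ is the product of four maps:
\begin{itemize}
\item $B^{-n}$ on the base;
\item the identity on $Z$;
\item a translation followed by $\Upsilon^{-1}$ in the variables
$(s,\zeta)$;
\item $P^{-n'}$ in the variables $x^j$, where $|n'-n|$ is bounded.
\end{itemize}
By \eqref{rho}, it follows that
$\|\mathsf e\circ F^{-n}\|_{C^r}\le C\varepsilon e^{2.2r\rho n}$.
Moreover $u\circ F^{-n}$ is affine, with derivative $O(b^{-n})$. By
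\eqref{moll}, the function $\Delta_{i,n}(u\circ F^{-n}/\sigma)$ has
$C^r$ norm $O(b^{-\theta n})$. Finally
$e^{2.2r\rho}=b^{2.2r/\ell}\le b^{\theta/2}$, by the choice of $\ell$.
\end{proof}

We can now define the example:
\begin{equation}\label{f}
\psi=\sum_{n\ge1}\Phi_n\circ F^{-n},\qquad
f=\mathsf G_\psi\circ F\circ h .
\end{equation}
By Lemma \ref{tower}, $\|\psi\|_{C^r}=O(\varepsilon)$. So $f$ is a
volume preserving $C^r$ diffeomorphism, and $f\to F$ in $C^r$ as
$\varepsilon\to0$. It is a skew product $f(x,p)=(Bx,f_xp)$, and each
$f_x$ preserves the volume of $V$.

\begin{proposition}\label{nonergodic}
The map $f$ is not ergodic.
\end{proposition}

\begin{proof}
The series $\eta=\sum_{n\ge2}\sum_{j=1}^{n-1}\Phi_n\circ F^{-j}$
converges uniformly. Its sum lies in $\mathcal S$ and satisfies
$\eta+\psi=(\Phi+\eta)\circ F^{-1}$. By Lemma \ref{tower},
$\mathsf G_\eta$ is the identity on $\mathcal U$. The map $h$ is the
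identity outside $\mathcal U$, so the two maps commute. By
\eqref{rules},
\[
\mathsf G_\eta\,f=\mathsf G_{\eta+\psi}\,F\,h
=F\,\mathsf G_\Phi\,\mathsf G_\eta\,h
=F\,\widehat h\,\mathsf G_\eta .
\]
Hence $E=\mathsf G_\eta^{-1}((\T^{\ell+1})^2\times E_0)$ is
$f$-invariant mod $0$. Since $\mathsf G_\eta$ preserves volume,
$0<m(E)<1$.
\end{proof}

\section{The example: accessibility}\label{access}

In this section we compute the holonomies of $f$ around some explicit
loops, and complete the proofs.

The map $B$ expands its unstable space by $b^2$ and contracts its
stable space by a factor at most $e^{-1.8\rho}$. By Lemma
\ref{flow}(b), in an adapted metric on $V$ and for small $\varepsilon$,
\[
\|Df_x\|\le b^{1.5},\qquad\|Df_x^{-1}\|\le e^{1.5\rho}.
\]
So $F$, and hence $f$ for small $\varepsilon$, is partially hyperbolic
with constant rates and with center tangent to the fibers. By the
characterization of strong leaves \cite{HPS}, two points lie on the
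same stable leaf if their $n$-th iterates are at distance
$O(e^{-1.7\rho n})$. They lie on the same unstable leaf if their $n$-th
preimages are at distance $O(b^{-1.8n})$.

Let $x,x'$ lie on the same stable leaf of $B$, and write $f^n_x$ for
the fiber map of $f^n$ over $x$. Consecutive terms of the sequence
$(f^n_{x'})^{-1}f^n_x$ differ by $O(e^{-0.3\rho n})$, and so do their
inverses. The limit $\mathsf H_{x,x'}$ is therefore a volume preserving
homeomorphism of $V$, and it varies continuously with $x,x'$ on local
leaves. Summing the tail of the series shows that the $n$-th iterates
of $(x,p)$ and $(x',\mathsf H_{x,x'}p)$ are at distance
$O(e^{-1.8\rho n})$. So these two points lie on the same stable leaf.
The same construction works along unstable leaves.

\begin{lemma}\label{loop}
For all $p\in V$, $0\le j\le J$ and $\tau\in\R$, the points $(0,0,p)$
and $(0,0,\widehat h^j_\tau p)$ lie in the same accessibility class.
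\end{lemma}

\begin{proof}
Since $0\notin U$, we have $f=F$ over $\{x_1=0\}$. Any two points of
$\T^{\ell+1}$ are joined by an $su$-path of $P^2$. So, for fixed $p$,
all points $(0,x_2,p)$ lie in one class.

The orbit of $o$ meets $U$ only at $o$. It follows from \eqref{f} and
\eqref{rules} that, for $n\ge1$,
\[
f^{-n}(o,x_2,p)=F^{-n}(o,x_2,p),\qquad
f^n(o,x_2,p)=F^n\,\mathsf G_{\Phi_1+\dots+\Phi_n}\,h(o,x_2,p).
\]
By the first formula, $(o,x_2,p)$ lies on the unstable leaf of
$(0,x_2,p)$.

Write $\widehat h(o,x_2,p)=(o,x_2,p')$. By the second formula,
$f^n(o,x_2,p)$ differs from $F^n(o,x_2,p')$ by a translation of size
$O(b^{-\theta n})=O(e^{-5\rho n})$. The point $F^n(o,x_2,p')$ is within
$O(e^{-1.8\rho n})$ of $F^n(0,x_2,p')=f^n(0,x_2,p')$. So $(o,x_2,p)$
lies on the stable leaf of $(0,x_2,p')$.

For $|\tau|\le\varepsilon$, a suitable choice of $x_2$ gives
$p'=\widehat h^j_\tau p$. The general case follows by composition.
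\end{proof}

\begin{proposition}\label{class}
The map $f$ has an open accessibility class of full volume.
\end{proposition}

\begin{proof}
We first show that the flows $\widehat h^j$ generate a group acting
transitively on $\Omega$. The flows with $j\ge2$ bring $(q,\zeta)$ to
$(q_0,\zeta_0)$. Then $\widehat h^0$ brings $w$ to $0$, and
$\widehat h^1$ brings $t$ to $0$. Over $(q_0,\zeta_0)$, the maps
$\widehat h^1_t$, $\widehat h^0_{1/2}$, $\widehat h^1_{-t}$,
$\widehat h^0_{-1/2}$ act successively on $Z$ by
\[
(y,0,0)\mapsto(y,t,0)\mapsto(H_ty,t,\tfrac12)\mapsto(H_ty,0,\tfrac12)
\mapsto(H_0^{-1}H_ty,0,0).
\]
Transitivity now follows from Proposition \ref{path}(2).

By Lemma \ref{loop}, the set $\{(0,0)\}\times\Omega$ lies in one class
$\mathcal O$. Over $(0,0)$ the map $f$ acts as $T$, which has fixed
points in $\Omega$. Since $f$ permutes the classes,
$f(\mathcal O)=\mathcal O$. So $\mathcal O$ contains
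$\{(0,0)\}\times\bigcup_{n\in\Z}T^n\Omega$. By Lemma \ref{flow}(a), this
is an open subset of full volume of the fiber.

Every base point is joined to $(0,0)$ by an $su$-path of $B$, and the
holonomies preserve the volume of $V$. Hence $\mathcal O$, which is
$\sigma$-compact, has full volume in every fiber, and
$m(\mathcal O)=1$. By continuity of the holonomies, $\mathcal O$ has
nonempty interior. An accessibility class with nonempty interior is
open.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take $f$ as in \eqref{f}, with $\varepsilon$ small. Item (1) and the
description of the center were obtained above, and item (3) is
Proposition \ref{nonergodic}. A bi-saturated set either contains
$\mathcal O$ or is disjoint from it, so Proposition \ref{class} gives
item (2).
\end{proof}

\begin{proof}[Proof of Corollary B]
Let $E$ be the invariant set of Proposition \ref{nonergodic}. The
normalized restrictions of $m$ to $E$ and to $M\setminus E$ are mutually
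singular $acip$'s. By \cite[Theorem D]{Z}, each has full support and
almost every orbit for each is dense. By \cite[Section 5]{Z}, the set
where the density of an $acip$ is positive is bi-essentially saturated.
This applies to $E$. Since $f$ is essentially accessible and
$0<m(E)<1$, the set $E$ is not essentially bi-saturated.
\end{proof}

\begin{remark}
The dimension of $M$ is $10\ell+22$, where $\ell\ge5r/\theta$, and we
have not tried to reduce it. Finite smoothness enters through Lemma
\ref{tower}, where the gain $b^{-\theta n}$ must beat the loss
$e^{2.2r\rho n}$. The construction does not give a $C^\infty$ example.
\end{remark}

\begin{remark}
The map $f$ is not accessible. Indeed, $T$ has fixed points
$p\notin\overline\Omega$, and for these the torus
$(\T^{\ell+1})^2\times\{p\}$ is an accessibility class. So Theorem A
does not decide whether accessibility itself implies ergodicity. Nor
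does it conflict with the density of stable ergodicity.
\end{remark}

\end{document}
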